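\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbS}{{\mathbb S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ocM}{\overline{\mathcal M}}
\newcommand{\obM}{\overline{\mathbf M}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
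\title[Galois alterations]{Galois alterations and orbifold resolution
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We prove two things in this paper. The first is that every finite \'etale
cover of affine space in characteristic $p$, however wild, is a family of
curves with a smooth relative compactification. The second is deduced from it:
every variety over a perfect field has a resolution of singularities by a
smooth Deligne--Mumford stack, in fact by the quotient stack of a smooth
variety by a finite group.

We begin with the problem which the second result solves.

\subsection{Alterations -- separable and Galois}
The moduli space $\obM_g$ of stable curves is singular, but it is the
quotient of a smooth projective variety by a finite group. This was shown by
Looijenga \cite{Lo} and by Pikaart and de Jong \cite{PdJ}. Abramovich, Corti
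and Vistoli \cite{ACV} found such a variety which is a fine moduli space of
admissible covers. One may ask whether, after a birational modification,
\emph{every} projective variety is a quotient of this kind. In characteristic
$0$ Hironaka's theorem allows the group to be trivial, and so does the theorem
of Cossart and Piltant \cite{CP} in dimension three. In characteristic $p$ and
arbitrary dimension, the main tools have been two theorems of de Jong.

The first \cite[Theorem 4.1]{dJ} gives, for a variety $X$ over a perfect
field $k$, an alteration $Y\to X$ with $Y$ smooth and $k(Y)/k(X)$ separable.
This extension need not be Galois. The second \cite[Theorem 7.3]{dJ} gives,
for $k$ algebraically closed, an alteration with $Y$ smooth and a finite group
$G$ acting on $Y$, such that $k(Y)^G/k(X)$ is purely inseparable. This
extension need not be trivial. So the variety $Y/G$ with quotient
singularities is only a purely inseparable alteration of $X$; see
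\cite[Corollary 7.4]{dJ}, \cite{dJ2} and \cite[Section 2]{AO}. The difficulty
of making the alteration separable and Galois at once was pointed out, for
instance, by Kedlaya \cite[Section 2.3]{Ke2}.

Later refinements went in other directions. Gabber \cite{ILO} and Temkin
\cite{Te} control the primes dividing the degree. Bhatt and Snowden \cite{BS}
make the alteration \'etale over a given finite set of smooth points. Knaf and
Kuhlmann \cite{KK} uniformize one valuation at a time in a Galois extension.

Here we remove the inseparable extension. Say that an affine variety has
\emph{\'etale coordinates} if it admits an \'etale morphism to an affine
space. On a quasi-projective variety over a perfect field, every finite set of
smooth points has an affine neighborhood of this kind.

\begin{theorem}\label{Th:main}
Let $X$ be a projective variety over a perfect field $k$ of characteristic
$p>0$. Let $U\subset X$ be a dense affine open subset with \'etale
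coordinates, and let $V\to U$ be a connected finite \'etale cover. There are a
smooth projective variety $Y$, a finite group $G$ acting on $Y$, and a
$G$-invariant morphism $\pi:Y\to X$, such that
\begin{enumerate}
\item $\pi^{-1}(U)\to U$ is a $G$-torsor which factors through $V$, and
\item $Y\smallsetminus\pi^{-1}(U)$ is a $G$-strict normal crossings divisor.
\end{enumerate}
\end{theorem}

Thus $[Y/G]$ is a smooth proper Deligne--Mumford stack, and the morphism
$[Y/G]\to X$ is an isomorphism over $U$.

\begin{corollary}\label{Cor:main}
Every variety over a perfect field admits a proper birational morphism from a
smooth Deligne--Mumford stack. Every finitely generated extension of a perfect
field is the function field of the quotient of a smooth projective variety by
a finite group.
\end{corollary}

In particular, resolution of singularities in the weak sense is equivalent to
its special case for quotients of smooth varieties by finite groups.

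Two limitations should be stated. The stabilizers in $[Y/G]$ may have order
divisible by $p$; if they could always be made tame, then destackification
\cite{BR} would give a resolution by a variety. Also, we preserve $U$, and we
do not claim to preserve the entire smooth locus of $X$.

\subsection{Summary of the paper}

\subsubsection{The obstacle}\label{Sec:obstacle}
De Jong fibers $X$ in curves, passes to a Galois cover of the base over which
the curves have stable reduction, and applies induction to that cover. So at
the next step one must fiber a \emph{cover} in curves, using only functions
which come from below. The generic fiber is then regular, but it is often not
smooth. For example, let $(a,b,u)$ be coordinates on $\bbA^3$, and consider
$$\eta_1^p-u^{p-1}\eta_1=a,\qquad \eta_2^p-u^{p-1}\eta_2=b.$$
This is a Galois cover, \'etale where $u\ne0$, and its differential has rank
$1$ along $u=0$. For any fibration of $\bbA^3$ in curves such that the plane
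$u=0$ dominates the base, the generic fiber upstairs fails to be smooth. An
inseparable extension of the base is needed to repair it.

\subsubsection{Fibrations which are constant at infinity}
The remedy is to make the fibers meet the branch divisor at \emph{fixed}
points, and to make them all agree there to very high order. By Hensel's lemma
the cover is then formally a product near those points. It comes from a curve
over the perfect field $k$, so its normalization is smooth over the base.

A general fibration of this kind has singular fibers. On $\bbA^n$ in
characteristic $p$ we can get rid of them: $p$-th powers are used to place the
points at infinity, and the remaining terms are chosen so that there are no
critical points. This is Theorem \ref{Th:fibration}, the main new step.

\subsubsection{Extending morphisms}
One must also arrange that the smooth model maps to $X$. De Jong does this by
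marking additional points on the fibers, which would force us to shrink $U$.
In Section \ref{Sec:extension} we instead lift the morphism, over an \'etale
cover, to a morphism to an abelian variety. It then extends to every regular
compactification.

\subsubsection{Level structures and the induction}
In Section \ref{Sec:induction} we add level structures to the family of
curves. This gives a finite \'etale cover of the whole of $\bbA^{n-1}$, and the
induction closes. Section \ref{Sec:resolution} contains the proof of Theorem
\ref{Th:main}, together with versions for group actions, for Deligne--Mumford
stacks, and for degenerations over a discrete valuation ring.

\subsection{What is borrowed}
The induction through stable curves is de Jong's, and elementary fibrations
are due to Artin \cite{Ar}. The idea of choosing a nonlinear fibration of
affine space \emph{after} the cover has been given is Achinger's \cite{Ac}. He
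used a fibration in affine lines to make Swan conductors constant. We need the
cover itself to have a smooth relative compactification, and we use fibers of
large genus. Modifying a map by $p$-th powers goes back to Abhyankar and Katz,
and was developed in \cite{Ke1} and \cite{Ac}. Section \ref{Sec:extension}
combines the main theorem of \cite{Ke1} with Jouanolou's device \cite{Jo}.
The use of stacky modifications to absorb wild ramification has been advocated
by Rydh \cite{Ry}.

\subsection{Summary of notation}
\begin{itemize}
\item $\bbS=\Spec R$ --- the base scheme, with function field $k$.
\item $V\to\bbA^n$ --- a finite \'etale cover.
\item $t:\bbA^n\to W=\bbA^{n-1}$ --- the fibration adapted to $V$.
\item $\cC\to W$, $P\to W$ --- relative compactifications of $\bbA^n$ and $V$.
\item $M_{g,r}$ --- a projective moduli scheme of $r$-pointed curves with
level structure.
\item $Y^\circ\subset Y$, $S^\circ\subset S$ --- good compactifications.
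\end{itemize}

\section{Terminology}

In this section we fix our conventions and recall what is needed about stable
curves and toroidal resolution.

\subsection{Covers and good compactifications}
From now on all schemes have characteristic $p>0$. A \emph{variety} is an
integral separated scheme of finite type over a field. A \emph{cover} is a
finite, \'etale, surjective morphism; its source may be disconnected. Finite
groups are constant group schemes. A cover of degree $d$ is dominated by a
torsor under the symmetric group on $d$ letters.

\subsubsection{The base}
We treat two cases together:
\begin{enumerate}
\item[(I)] $R=k$ is a perfect field;
\item[(II)] $R$ is a complete discrete valuation ring with fraction field $k$.
\end{enumerate}
In case (II), the words \emph{after extending the base} allow us to replace
$k$ by a finite extension and $R$ by its integral closure. In case (I) they
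allow nothing: the field is never changed. We give $\bbS$ the trivial
logarithmic structure in case (I), and the one defined by the closed point in
case (II). Only case (I) is used for Theorem \ref{Th:main}.

\begin{definition}
Let $Y^\circ$ be a smooth $k$-scheme with an action of a finite group $G$. A
\emph{good compactification} of $Y^\circ$ is a regular projective
$\bbS$-scheme $Y$ with a $G$-action, containing $Y^\circ$ equivariantly as a
dense open subset, such that
\begin{enumerate}
\item $Y\smallsetminus Y^\circ$ is a strict normal crossings divisor;
\item this divisor is $G$-\emph{strict}, that is, distinct components in the
same $G$-orbit are disjoint; and
\item with the logarithmic structure defined by this divisor, $Y$ is log
smooth over $\bbS$.
\end{enumerate}
\end{definition}

In case (I) the scheme $Y$ is smooth, and (3) follows from (1).

\subsection{Stable curves}

\subsubsection{Level structures}\label{Sec:level}
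Let $g\ge2$, and fix $m\ge3$ prime to $p$. Over $\mathbb Z[1/m]$, the
normalization $\obM_g^{(m)}$ of $\obM_g$ in the space of smooth curves with
level-$m$ structure is a projective scheme. It has a morphism to the stack
$\ocM_g$, whose restriction over $\cM_g$ is a cover; see \cite{De} or
\cite[Section 7.2]{ACV}. The morphism $\ocM_{g,r}\to\ocM_g$ is representable
and projective. Hence
$$M_{g,r}=\bigl(\obM_g^{(m)}\times_{\ocM_g}\ocM_{g,r}\bigr)\times\bbS$$
is a projective $\bbS$-scheme carrying a family of stable $r$-pointed curves,
and it restricts to a cover of $\cM_{g,r}\times\bbS$.

\subsubsection{Extending isomorphisms}\label{Sec:isom}
The diagonal of $\ocM_{g,r}$ is finite. So, given two families of stable
pointed curves over a normal noetherian scheme, an isomorphism between them
over a dense open subset extends uniquely.

\subsection{Toroidal resolution}
We use the following theorem; see \cite[Expos\'e VIII, Section 3.4]{ILO}, and
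also \cite{Ni}. A noetherian log regular scheme $C$ has a projective log
\'etale modification $Y\to C$, with $Y$ regular and with normal crossings
boundary, to which the automorphisms of the log scheme $C$ lift. It is an
isomorphism over the locus where the logarithmic structure is trivial. If a
finite group $G$ acts, then blowing up strata of the boundary makes it
$G$-strict \cite[7.2]{dJ}.

\begin{lemma}\label{Lem:nodal}
Let $S$ be a good compactification of $S^\circ$. Let $C\to S$ be a finite
disjoint union of families of stable pointed curves, smooth over $S^\circ$, and
let $C^\circ$ be the complement of the markings in $C|_{S^\circ}$. If a finite
group $G$ acts on the $\bbS$-scheme $C$ and preserves $C^\circ$, then the
$G$-scheme $C^\circ$ has a good compactification.
\end{lemma}

\begin{proof}
\'Etale locally at a node, $C\to S$ has an equation
$xy=s_1^{a_1}\cdots s_l^{a_l}$, where the $s_i$ define components of
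$S\smallsetminus S^\circ$. The markings are disjoint sections in the smooth
locus. So $C$, with the logarithmic structure defined by
$C\smallsetminus C^\circ$, is log smooth over $S$. It is therefore log smooth
over $\bbS$ and log regular. It is projective over $\bbS$, and $G$ acts on it
as a log scheme. The theorem just quoted now applies.
\end{proof}

\section{Fibrations of affine space}

In this section $k$ is a perfect field and $n\ge2$. We write
$W=\bbA^{n-1}=\Spec k[w_1,\dots,w_{n-1}]$.

\subsection{The statement}

\begin{theorem}\label{Th:fibration}
Let $V\to\bbA^n$ be a cover. There are a smooth morphism $t:\bbA^n\to W$, a
smooth projective morphism $P\to W$ of relative dimension $1$, and an open
immersion $V\subset P$ over $W$, such that
\begin{enumerate}
\item the reduced complement $P\smallsetminus V$ is finite and \'etale over
$W$;
\item every component of every geometric fiber of $P\to W$ has genus at least
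$2$; and
\item the action of $\Aut(V/\bbA^n)$ extends to $P$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the section. We first prepare the polynomials
which will locate the points at infinity.

\begin{lemma}\label{Lem:polynomials}
Let $q\in k[z_1,\dots,z_r]$ be nonzero, and let $N\ge2$. There are monic
polynomials $\psi_1,\dots,\psi_r\in k[z]$ such that
$\phi_i=\psi_i^p+z$ has degree at least $N$, and
$$q(\alpha_1,\dots,\alpha_r)\ne0$$
whenever $\alpha_i\in\bar k$ is a root of $\phi_i$ for every $i$.
\end{lemma}

\begin{proof}
View $q$ as a polynomial in $z_2,\dots,z_r$, and let $c(z_1)$ be one of its
nonzero coefficients. The ring $k[z]/\sqrt{(c)}$ is a finite product of perfect
fields. So there are monic polynomials $\psi_1$ of all large degrees with
$\psi_1^p\equiv1-z$ modulo $\sqrt{(c)}$. Then $\phi_1$ takes the value $1$ at
every root of $c$. It follows that
$$q_1=\prod_{\phi_1(\alpha)=0}q(\alpha,z_2,\dots,z_r)\ \in\ k[z_2,\dots,z_r]$$
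is nonzero. We conclude by induction on $r$, applied to $q_1$.
\end{proof}

\subsection{Construction of the fibration}

\subsubsection{An equation for the cover near infinity}\label{Sec:equation}
Let $x_1,\dots,x_n$ be the coordinates on $\bbA^n\subset\bbP^n$. We use the
chart of $\bbP^n$ with coordinates
$$u=1/x_n,\qquad z_i=x_i/x_n\quad(1\le i\le n-1),$$
in which the hyperplane at infinity is $u=0$.

The generic fiber of $V\to\bbA^n$ is an \'etale algebra over an infinite
field, so it has a single generator. Multiplying the generator by a power of
$u$, we make it integral at the generic point of $u=0$. Hence this point has
an affine neighborhood $\Omega$ in our chart, with a monic polynomial
$\Phi\in\cO(\Omega)[y]$, such that
\begin{enumerate}
\item over $\Omega\cap\{u\ne0\}$ the cover $V$ is given by $\Phi(y)=0$, and
\item the discriminant of $\Phi$ is $u^\delta$ times a unit, for some
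$\delta\ge0$.
\end{enumerate}
Choose a nonzero $q\in k[z_1,\dots,z_{n-1}]$ such that $\Omega$ contains the
locus $\{u=0,\ q\ne0\}$. Note that $q$ and $\delta$ are fixed before any
fibration is chosen.

\subsubsection{The map}
By Lemma \ref{Lem:polynomials} we find monic polynomials
$\phi_i=\psi_i^p+z$, for $1\le i\le n-1$, of degrees
$$e_i\ge\max(4,\,2\delta+1),$$
such that the finite scheme
$$B=\{u=\phi_1(z_1)=\dots=\phi_{n-1}(z_{n-1})=0\}$$
lies in $\Omega$. Each $e_i$ is divisible by $p$. Since $\phi_i'=1$, the scheme
$B$ is \'etale over $k$.

With the conventions $x_0=x_n$ and $z_0=1$, define $t=(t_1,\dots,t_{n-1})$ by
\begin{equation}\label{Eq:map}
t_i=x_n^{e_i}\,\phi_i(x_i/x_n)+x_{i-1}.
\end{equation}

\subsubsection{There are no critical points}
The polynomial $t_i$ differs from $x_ix_n^{e_i-1}+x_{i-1}$ by a $p$-th power.
Thus
$$dt_i=x_n^{e_i-1}dx_i-x_ix_n^{e_i-2}dx_n+dx_{i-1}.$$
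The matrix $(\partial t_i/\partial x_j)_{1\le i,j\le n-1}$ is triangular, with
diagonal entries $x_n^{e_i-1}$. So it is invertible where $x_n\ne0$. At a point
where $x_n=0$, the forms $dt_1,\dots,dt_{n-1}$ equal
$dx_n,dx_1,\dots,dx_{n-2}$. In both cases they are independent, so $t$ is
smooth.

\subsubsection{Compactifying the fibers}
Let $\cC\subset\bbP^n\times W$ be defined by homogenizing the equations
$t_i=w_i$ with respect to the variables $x$. The part of $\cC$ in
$\bbA^n\times W$ is the graph of $t$, which we identify with $\bbA^n$.

The leading form of $t_i$ is congruent to $x_i^{e_i}$ modulo $x_n$. So all the
points of $\cC$ at infinity lie in the chart of \ref{Sec:equation}. There the
equations of $\cC$ are
\begin{equation}\label{Eq:infinity}
f_i=w_iu^{e_i},\qquad\text{where}\quad f_i=\phi_i(z_i)+z_{i-1}u^{e_i-1}.
\end{equation}
In particular the part of $\cC$ at infinity is $B\times W$. At each point of
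$B$ the functions $u,f_1,\dots,f_{n-1}$ form a regular system of parameters on
$\bbP^n$. It follows that $\cC\to W$ is smooth along $B\times W$ as well.

The geometric fibers of $\cC\to W$ are smooth complete intersection curves of
multidegree $(e_1,\dots,e_{n-1})$. They are connected, and they have genus at
least $2$ because $\sum e_i\ge4(n-1)>n+1$.

\subsection{The cover at infinity}
Let $P$ be the normalization of $\cC$ in $V$. It is finite over $\cC$, hence
projective over $W$, and its restriction over $\bbA^n$ is $V$. Property (3) of
the theorem is clear. Property (2) follows from the genus estimate above once
$P\to W$ is known to be smooth. We already know that $V\to W$ is smooth, so it
remains to study $P$ over $b\times W$, for a point $b\in B$.

\subsubsection{The equation is formally constant}
Let $\kappa$ be the residue field of $b$, and write $\kappa[w]$ for
$\kappa[w_1,\dots,w_{n-1}]$. Choose an affine neighborhood
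$\Omega_b\subset\Omega$ of $b$ which contains no other point of $B$. Let $A$
be the coordinate ring of $\cC\cap(\Omega_b\times W)$, and let $\Lambda$ be its
$u$-adic completion. We have
$$\widehat\cO_{\bbP^n,b}=\kappa[[u,f_1,\dots,f_{n-1}]].$$
By (\ref{Eq:infinity}) we can identify $\Lambda$ with $\kappa[w][[u]]$, in such
a way that the projection $\cC\to\bbP^n$ is given by
$$\gamma:\widehat\cO_{\bbP^n,b}\longrightarrow\Lambda,\qquad
u\mapsto u,\quad f_i\mapsto w_iu^{e_i}.$$
Compare this with the homomorphism
$$\gamma_0:\widehat\cO_{\bbP^n,b}\longrightarrow\kappa[[u]]\subset\Lambda,
\qquad u\mapsto u,\quad f_i\mapsto0.$$
The two agree modulo $u^{2\delta+1}$. Hence so do the polynomials
$\Phi_1=\gamma(\Phi)$ and $\Phi_0=\gamma_0(\Phi)$. The discriminant of $\Phi_0$
is $u^\delta$ times a unit. By Lemma \ref{Lem:hensel} in the appendix, there is
an isomorphism of $\Lambda$-algebras
\begin{equation}\label{Eq:constant}
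\Lambda[y]/(\Phi_1)\ \simeq\ \Lambda\otimes_{\kappa[[u]]}E,
\qquad\text{where}\quad E=\kappa[[u]][y]/(\Phi_0).
\end{equation}

\subsubsection{The normalization is smooth}
The algebra $E$ is finite, free and generically \'etale over $\kappa[[u]]$.
Since $\kappa$ is perfect, the normalization of $E$ is isomorphic as a
$\kappa$-algebra to $\prod_j\kappa_j[[v_j]]$, for finite separable extensions
$\kappa_j/\kappa$. Now
$$\Lambda\otimes_{\kappa[[u]]}\prod_j\kappa_j[[v_j]]
=\prod_j\kappa_j[w][[v_j]].$$
This ring is regular, it is finite and free over $\Lambda$, and it agrees with
(\ref{Eq:constant}) after inverting $u$. It is therefore the normalization of
(\ref{Eq:constant}).

The ring $A$ is excellent, so $A\to\Lambda$ is a regular homomorphism, and
normalization commutes with this base change. Thus
$\prod_j\kappa_j[w][[v_j]]$ is the completion of $P$ along the inverse image of
$b\times W$. The reduced inverse image is consequently a Cartier divisor,
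isomorphic over $W$ to $\coprod_jW\otimes_k\kappa_j$. It is finite and \'etale
over $W$, and $P\to W$ is smooth along it. This completes the proof of Theorem
\ref{Th:fibration}. \qed

\begin{remark}\label{Rem:imperfect}
Over an arbitrary field of characteristic $p$, the theorem holds after a
finite purely inseparable extension. Indeed, it holds over the perfect
closure, and all the data involved are of finite presentation.
\end{remark}

\section{Extending morphisms}\label{Sec:extension}

In this section we show that, after passing to a cover, a morphism from an
affine scheme to a projective scheme extends over every regular
compactification.

\subsection{Two known results}

\subsubsection{Kedlaya's covers}\label{Sec:kedlaya}
A geometrically reduced projective scheme of pure dimension $N$ over a field
of characteristic $p$ has a finite morphism to $\bbP^N$ which is \'etale over
$\bbA^N$; see \cite[Theorem 1]{Ke1}. Apply this to the $N$-th power of an
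elliptic curve over $\bbF_p$. We get an abelian variety $J$ over $\bbF_p$ and a
finite morphism $J\to\bbP^N$ which restricts to a cover of $\bbA^N$.

\subsubsection{Targets without rational curves}\label{Sec:abhyankar}
Let $T\to Y$ be a proper morphism to a regular integral noetherian scheme, and
suppose that no geometric fiber contains a rational curve. Then every rational
section extends to a section. This goes back to Abhyankar; see
\cite[Proposition 6.2]{GLL}. In particular, a rational map from a regular
noetherian $\bbF_p$-scheme to $J$ is a morphism. For smooth varieties this is
Weil's extension theorem.

\subsection{The extension property}

\begin{proposition}\label{Prop:extension}
Let $V$ be an affine $k$-scheme of finite type, and let $\varphi:V\to X$ be an
$\bbS$-morphism to a projective $\bbS$-scheme. There is a cover $V_1\to V$
with the following property. If $Y$ is a regular noetherian $\bbS$-scheme,
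$Y^\circ\subset Y$ is a dense open subset, and $Y^\circ\to V_1$ is an
$\bbS$-morphism, then the composite $Y^\circ\to X$ extends to $Y$.
\end{proposition}

\begin{proof}
Embed $X$ in $\bbP^r\times\bbS$, where $\bbP^r$ is taken over $\bbF_p$. Since
$Y^\circ$ is schematically dense in $Y$, it suffices to extend the morphism to
$\bbP^r$.

The morphism $V\to\bbP^r$ is given by sections $s_0,\dots,s_r$ generating a
line bundle $\cL$. As $V$ is affine, there are sections $\tau_0,\dots,\tau_r$
of $\cL^{-1}$ with $\sum s_i\tau_i=1$. Consider the composite with the Segre
embedding,
$$V\xrightarrow{\ (s,\tau)\ }\bbP^r\times\bbP^r\subset\bbP^N.$$
It avoids the hyperplane $\sum s_i\tau_i=0$, whose complement we identify with
$\bbA^N$. Take $J\to\bbP^N$ as in \ref{Sec:kedlaya}. Then
$V_1=V\times_{\bbP^N}J$ is a cover of $V$.

Given $Y^\circ\to V_1$, the morphism $Y^\circ\to J$ extends to $Y$ by
\ref{Sec:abhyankar}. The resulting morphism $Y\to\bbP^N$ factors through
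$\bbP^r\times\bbP^r$, because its restriction to $Y^\circ$ does. Its first
component is the required extension.
\end{proof}

\section{Galois covers of affine space}\label{Sec:induction}

In this section we carry out the induction. The base $\bbS$ is of either type
(I) or type (II).

\subsection{The statement}

\begin{theorem}\label{Th:affine-space}
Let $V\to\bbA^n_k$ be a cover, and let $\varphi:V\to X$ be an $\bbS$-morphism
to a projective $\bbS$-scheme. After extending the base, there are a finite
group $G$, a $G$-torsor $Y^\circ\to\bbA^n_k$, a morphism $Y^\circ\to V$ over
$\bbA^n_k$, and a good compactification $Y$ of the $G$-scheme $Y^\circ$, such
that the composite $Y^\circ\to X$ extends to $Y$.
\end{theorem}

\subsection{The proof}
We argue by induction on $n$.

\subsubsection{Reduction to a torsor}
We are free to replace $V$ by a cover of $V$. Replacing it by the cover $V_1$
of Proposition \ref{Prop:extension}, we make the assertion about $X$
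automatic. If $n=1$, we further replace $V$ by its fiber product with the cover
$y^p-y=x^l$, where $l\ge5$ is prime to $p$; the latter curve has genus at least
$2$. Finally, we may assume that $V\to\bbA^n$ is a torsor under a finite group
$H$.

Suppose $n=0$. In case (I) take $Y=Y^\circ=V$. In case (II), extend the base
so that $V$ is the trivial torsor, and take $Y=H\times\bbS$. From now on
$n\ge1$.

\subsubsection{The family of curves}
Put $W=\bbA^{n-1}_k$. After extending the base, we have $t:\bbA^n\to W$ and
$V\subset P\to W$ with the properties listed in Theorem \ref{Th:fibration}.
For $n\ge2$ this is that theorem together with Remark \ref{Rem:imperfect}. For
$n=1$ we take the smooth compactification of the curve $V$; in case (II) it
exists, with \'etale boundary, after a finite purely inseparable extension of
$k$. The group $H$ acts on $P$ over $W$.

Choose a connected cover $W_1\to W$ which splits both $P\smallsetminus V$ and
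the finite \'etale part of the Stein factorization of $P\to W$. Then
$P\times_WW_1$ is a disjoint union of families $P_j\to W_1$ of smooth connected
curves of genera $g_j\ge2$. The boundary of $P_j$ consists of disjoint
sections, say $r_j$ of them, which we order. We obtain a morphism
$$W_1\longrightarrow\cM=\prod_j\cM_{g_j,r_j}\ \subset\
\ocM=\prod_j\ocM_{g_j,r_j},$$
where all stacks and products are taken over $\bbS$.

\subsubsection{Compactifying the base}
With the notation of \ref{Sec:level}, set
$$X'=\prod_jM_{g_j,r_j},\qquad V'=W_1\times_{\ocM}X'.$$
All the fibers of $P\to W$ are smooth, so $V'$ is a cover of the whole affine
space $W$. It comes with a morphism to the projective $\bbS$-scheme $X'$.

Apply the induction hypothesis. After extending the base, we get a finite
group $G'$, a $G'$-torsor $S^\circ\to W$, a $W$-morphism $S^\circ\to V'$, and a
good compactification $S$ of $S^\circ$ over which the morphism to $X'$
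extends. Pull back the families of curves on the factors of $X'$, and take
their disjoint union. This gives a disjoint union $C\to S$ of families of
stable pointed curves, with
$$C|_{S^\circ}=P\times_WS^\circ.$$
The complement of the markings in this open subset is
$$Y^\circ=V\times_WS^\circ=V\times_{\bbA^n}\bigl(\bbA^n\times_WS^\circ\bigr).$$
The second expression shows that $Y^\circ\to\bbA^n$ is a torsor under
$G=H\times G'$ which factors through $V$.

\subsubsection{Extending the action}
The group $G$ acts on $P\times_WS^\circ$ and preserves the union of the
markings. This action lies over the action of $G'$ on $S^\circ$, which extends
to $S$. So an element $(h,g')\in G$ gives an isomorphism between $C$ and
$g'^*C$ over $S^\circ$.

Over a connected component of $S$, this isomorphism matches the connected
components of the two families. On each of them it is an isomorphism of stable
pointed curves, after the markings are reordered. Since $S$ is normal, it
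extends uniquely by \ref{Sec:isom}. By uniqueness, these extensions define an
action of $G$ on $C$.

Lemma \ref{Lem:nodal} now provides a good compactification of the $G$-scheme
$Y^\circ$. This proves Theorem \ref{Th:affine-space}. \qed

\section{Orbifold resolution}\label{Sec:resolution}

We now pass from affine space to arbitrary varieties and draw the
consequences.

\subsection{Varieties with \'etale coordinates}
The next lemma is due to Achinger \cite{Ac}. We recall its short proof, which
works over any field of characteristic $p$.

\begin{lemma}\label{Lem:noether}
An affine variety $U$ of dimension $n$ with \'etale coordinates is a cover of
$\bbA^n$.
\end{lemma}

\begin{proof}
Choose $y_1,\dots,y_N\in\cO(U)$ such that $dy_1,\dots,dy_n$ is a basis of
$\Omega^1_U$ and $\cO(U)$ is finite over $k[y_1,\dots,y_N]$, with $N\ge n$ as
small as possible. If $N>n$, the $y_i$ satisfy a nontrivial polynomial
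relation. Take $m$ divisible by $p$ and larger than the degree of this
relation, and put $y_i'=y_i-y_N^{m^i}$ for $i<N$. The relation shows that $y_N$
is integral over $k[y_1',\dots,y_{N-1}']$. Since $dy_i'=dy_i$, this contradicts
the choice of $N$. So $N=n$.
\end{proof}

\begin{theorem}\label{Th:general}
Let $U$ be an affine $k$-variety with \'etale coordinates; in case (II) assume
that it is geometrically integral. Let $V\to U$ be a cover, and let
$\varphi:V\to X$ be an $\bbS$-morphism to a projective $\bbS$-scheme. After
extending the base, there are a finite group $G$, a connected $G$-torsor
$Y^\circ\to U$ factoring through $V$, and a good compactification $Y$ of
$Y^\circ$ over which the morphism to $X$ extends.
\end{theorem}

\begin{proof}
Choose a cover $U\to\bbA^n$ by Lemma \ref{Lem:noether}, and apply Theorem
\ref{Th:affine-space} to $V\to\bbA^n$. We get a torsor $Y^\circ\to\bbA^n$ under
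a finite group $\Gamma$, with a good compactification $Y$. Replace $Y$ by a
connected component and $\Gamma$ by the stabilizer of that component. Then
$Y^\circ\to\bbA^n$ is a connected Galois cover, and $U$ is a connected
intermediate cover. Hence $Y^\circ\to U$ is a torsor under a subgroup
$G\subset\Gamma$. A $\Gamma$-strict divisor is also $G$-strict.
\end{proof}

\subsubsection{Proof of Theorem \ref{Th:main}}\label{Sec:proof-main}
Apply Theorem \ref{Th:general} in case (I) to $\varphi:V\to U\subset X$, and
let $\pi:Y\to X$ be the extension. It is $G$-invariant, since it is so on the
dense subset $Y^\circ$. The scheme $Y^\circ$ is proper over $U$, so it is closed
in $\pi^{-1}(U)$. It is also dense there, so $\pi^{-1}(U)=Y^\circ$. \qed

\subsubsection{Proof of Corollary \ref{Cor:main}}
In characteristic $0$ this follows from Hironaka's theorem. In characteristic
$p$, Chow's lemma reduces us to an open subset $X_0$ of a projective variety
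$X$. Since $k$ is perfect, $X_0$ contains a dense affine open subset $U$ with
\'etale coordinates. Apply Theorem \ref{Th:main} with $V=U$. Then
$[\pi^{-1}(X_0)/G]\to X_0$ is proper and birational, and $Y/G$ has function
field $k(X)$. \qed

\begin{corollary}
Let $U$ be an affine variety with \'etale coordinates over a perfect field of
characteristic $p$. Every connected cover of $U$ extends to a cover of some
smooth proper Deligne--Mumford stack which contains $U$ as the complement of a
normal crossings divisor.
\end{corollary}

\begin{proof}
In Theorem \ref{Th:main} we have $V=\pi^{-1}(U)/G_V$ for a subgroup
$G_V\subset G$. Take the cover $[Y/G_V]\to[Y/G]$.
\end{proof}

\begin{corollary}
For a perfect field $k$, the Grothendieck group of $k$-varieties is generated
by the classes of quotients of smooth projective varieties by finite groups.
\end{corollary}

\begin{proof}
The classes of two birational varieties differ by a combination of classes of
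smaller dimension. Use Corollary \ref{Cor:main} and induction on the dimension.
\end{proof}

\subsection{Group actions and stacks}
Here $k$ is a perfect field of characteristic $p$. The first statement is the
equivariant alteration theorem \cite[Theorem 7.3]{dJ} for projective
varieties, without its inseparable extension.

\begin{theorem}
Let a finite group $G_0$ act faithfully on a projective variety $X$, and let
$Z\subsetneq X$ be an invariant closed subset. There are a smooth projective
variety $Y$ with a faithful action of a finite group $G$, a surjection
$G\to G_0$, and an equivariant, generically \'etale alteration $Y\to X$, such
that
$$k(Y)^G=k(X)^{G_0}$$
and the inverse image of $Z$ is a $G$-strict normal crossings divisor.
\end{theorem}

\begin{proof}
After blowing up $Z$ and normalizing, we may assume that $X$ is normal and
that $Z$ is the support of a Cartier divisor. Choose a dense affine open subset
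$U\subset X/G_0$ with \'etale coordinates, whose inverse image $V\subset X$ is
a $G_0$-torsor over $U$ and misses $Z$. Apply Theorem \ref{Th:main} to
$V\to U\subset X/G_0$. Galois theory gives a surjection $G\to G_0$ for which
$\pi^{-1}(U)\to V$ is equivariant. Since $Y$ is normal and $X$ is finite over
$X/G_0$, this morphism extends to $Y\to X$. The inverse image of $Z$ is an
invariant divisor contained in the boundary.
\end{proof}

The next statement allows nontrivial generic stabilizers. It applies, for
instance, to any integral closed substack of $\ocM_{g,r}\otimes k$.

\begin{theorem}
Let $\cX$ be an integral proper Deligne--Mumford stack over $k$. There is a
proper birational morphism $[\widetilde Y/\widetilde G]\to\cX$, where
$\widetilde Y$ is smooth and projective and $\widetilde G$ is a finite group.
\end{theorem}

\begin{proof}
By Chow's lemma for stacks \cite[16.6 and 16.6.1]{LMB}, there is a proper,
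surjective, generically \'etale morphism $Z\to\cX$ from a projective scheme.
Choose a dense open substack $\cU$ over which it is a cover. Shrinking $\cU$,
we may assume that it is an \'etale gerbe over its coarse moduli space $U$, and
that $U$ is affine with \'etale coordinates. Let $V\to\cU$ be a connected
torsor under a finite group $H$ which factors through $Z$. Then $V$ is a scheme
and $V\to U$ is a cover. Apply Theorem \ref{Th:general} to this cover and the
morphism $V\to Z$, obtaining $G$, $Y^\circ$ and $Y$.

The scheme $V\times_UY^\circ$ is a torsor over $\cU$ under
$\widetilde G=H\times G$. Since $Y^\circ\to U$ is Galois and dominates $V$, we
have
$$V\times_UY^\circ=I\times Y^\circ,\qquad I=\Hom_U(Y^\circ,V),$$
and $G$ acts transitively on the finite set $I$. So the action of
$\widetilde G$ extends to $\widetilde Y=I\times Y$, and the morphism to $Z$
extends over each of its components. We get a morphism $\widetilde Y\to\cX$.
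The isomorphisms which express its $\widetilde G$-invariance over $\cU$ extend
uniquely, because $\widetilde Y$ is normal and $\cX$ has finite diagonal. The
resulting morphism $[\widetilde Y/\widetilde G]\to\cX$ is proper. As in
\ref{Sec:proof-main}, it is an isomorphism over $\cU$.
\end{proof}

\subsection{Degenerations}
Finally, case (II) gives a logarithmic form of semistable reduction in which
the function field changes only through the base.

\begin{theorem}
Let $R$ be a complete discrete valuation ring of characteristic $p$. Let $X$
be a flat projective $R$-scheme with geometrically integral generic fiber.
After a finite extension of $R$, there is a proper birational morphism
$[Y/G]\to X$, where $G$ is a finite group and $Y$ is a regular projective
$R$-scheme. Moreover, $Y$ is log smooth over $R$ with respect to a $G$-strict
normal crossings divisor containing the closed fiber.
\end{theorem}

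\begin{proof}
The generic fiber contains a dense affine open subset $U$ with \'etale
coordinates. Apply Theorem \ref{Th:general} with $V=U$ and with $\varphi$ the
inclusion in $X$, and argue as in \ref{Sec:proof-main}.
\end{proof}

\appendix
\section{A form of Hensel's lemma}

The following variant of the lemmas of Hensel and Krasner is standard. We
include a proof because we need it over a ring which is not local.

\begin{lemma}\label{Lem:hensel}
Let $\Lambda$ be a ring which is complete and separated for the $u$-adic
topology, where $u\in\Lambda$. Let $\Phi_0,\Phi_1\in\Lambda[y]$ be monic
polynomials of the same degree. Suppose that the discriminant of $\Phi_0$
divides $u^\delta$ and that $\Phi_0\equiv\Phi_1$ modulo $u^{2\delta+1}$. Then
the $\Lambda$-algebras $\Lambda[y]/(\Phi_0)$ and $\Lambda[y]/(\Phi_1)$ are
isomorphic.
\end{lemma}

\begin{proof}
The algebra $D=\Lambda[y]/(\Phi_0)$ is finite and free over $\Lambda$, hence
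$u$-adically complete. In $D$ the element $\Phi_0'(y)$ divides the
discriminant, so it divides $u^\delta$. The element $d=\Phi_1'(y)$ is congruent
to $\Phi_0'(y)$ modulo $u^{\delta+1}$. It is therefore a unit multiple of
$\Phi_0'(y)$, and it too divides $u^\delta$. Since
$\Phi_1(y)\in u^{2\delta+1}D$, we can write $\Phi_1(y)=d^2c$ with $c\in uD$.
Taylor expansion gives
$$\Phi_1(y+d\xi)=d^2\bigl(c+\xi+\xi^2h(\xi)\bigr)$$
for some $h\in D[\xi]$. By Hensel's lemma the factor in parentheses vanishes
for some $\xi\in uD$.

Sending $y$ to $y+d\xi$ defines a homomorphism $\Lambda[y]/(\Phi_1)\to D$. It
is surjective modulo $u$, hence surjective. Both sides are free
$\Lambda$-modules of the same finite rank, so it is an isomorphism.
\end{proof}

\end{document}
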